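\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\title{The exact sets of divergence of Fourier series of continuous functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\veps}{\varepsilon}
\newcommand{\TT}{\mathbb T}
\newcommand{\CT}{\mathcal C(\mathbb T)}
\newcommand{\AD}{A(\mathbb D)}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\begin{abstract}
By theorems of Carleson and of Kahane and Katznelson, a set is contained in the set of divergence of the Fourier series of a continuous function if and only if it has measure zero. We ask which sets are \emph{equal} to such a set of divergence. For the disc algebra we give a complete answer, in the form of a density condition. We also describe all the functions $x\mapsto\limsup|S_nf(x)-f(x)|$, up to absolute constants, and all the divergence indices. For arbitrary continuous functions, the same density condition is correct up to a $\sigma$-porous set, the sets of unbounded divergence are exactly the $G_\delta$ sets of measure zero, and no dense $G_\delta$ set is a set of divergence. The $\sigma$-porous error cannot be removed by a better metric condition: the only $\mathcal C^2$ diffeomorphisms of the circle that preserve the sets of divergence of continuous functions are the isometries.
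\end{abstract}

\maketitle

\section{Introduction}

\subsection{Description of the results}
Let $f$ be continuous on $\TT=\mathbb R/\mathbb Z$ and let $S_nf$ be the partial sums of its Fourier series. Put
$$R_nf=S_nf-f,\qquad \omega_f(x)=\limsup_{n\to\infty}|R_nf(x)|\in[0,\infty].$$
By Fej\'er's theorem, the series diverges exactly on $D(f)=\{\omega_f>0\}$. It diverges unboundedly on $U(f)=\{\omega_f=\infty\}$. Carleson \cite{Car66} proved that $D(f)$ is a null set, and Kahane and Katznelson \cite{KK66} proved that every null set is contained in some $U(f)$.

These two theorems identify the subsets of the sets of divergence, but not the sets themselves. To characterize the sets $D(f)$ and $U(f)$ is an old problem; see Ul'yanov's survey \cite{Uly83} and the first of the open problems listed in \cite{Kar23}. Clearly $D(f)$ is a $G_{\delta\sigma}$ and $U(f)$ is a $G_\delta$, and Lukashenko \cite{Luk82} showed that $D(f)$ may be neither an $F_\sigma$ nor a $G_\delta$. In the other direction, Erd\H os, Herzog and Piranian \cite{EHP54} and \'Sladkowska \cite{Sla61} treated sets of logarithmic measure zero, and Buzdalin \cite{Buz70,Buz74} treated closed null sets and some other special classes.

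We begin with the disc algebra $\AD$, which consists of the continuous functions whose Fourier coefficients of negative index vanish. Unless they are called open, arcs are closed and have positive length; $\TT$ itself is an arc. We write $|E|$ for the Lebesgue measure of $E$, and $Mg(x)$ for the supremum of the means of $|g|$ over the arcs containing $x$.

\begin{definition}
A sequence $(K_j)$ of \emph{finite} unions of arcs is \emph{sparse at} $x$ if $M\one_{K_j}(x)\le2^{-j}$ for all large $j$. A set $E\ne\TT$ is \emph{of sparse type} if it is a countable union of sets $\limsup_jK_j$, where each of the sequences $(K_j)$ is sparse at every point of $\TT\setminus E$.
\end{definition}

A shift of the index $j$ shows that this notion is invariant under bi-Lipschitz homeomorphisms of $\TT$.

\begin{theorem}\label{THMSET}
A set $E\subset\TT$ is equal to $D(f)$ for some $f\in\AD$ if and only if it is of sparse type. In that case $f$ can be chosen with uniformly bounded partial sums and with $D(\re f)=E$.
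\end{theorem}

This will follow from a description of the whole function $\omega_f$. For a continuous function $\psi\ge0$ on $\TT$, set
$$[\psi]=\int_\TT\psi+\sup_\TT\,(M\psi-\psi).$$
This is the functional that defines the class BLO of Coifman and Rochberg \cite{CR80}. A sequence $(\psi_j)$ of such functions is called \emph{admissible} if $\sum_j[\psi_j]<\infty$. The letters $c,C$ denote positive absolute constants, and $a\asymp b$ means $ca\le b\le Ca$.

\begin{theorem}\label{THMOSC}
\begin{enumerate}[\rm(1)]
\item For every $f\in\AD$ there is an admissible sequence $(\psi_j)$ such that $\omega_f\asymp\limsup_j\psi_j$ at every point.
\item For every admissible sequence $(\psi_j)$ there is $f\in\AD$ such that $\omega_f\asymp\omega_{\re f}\asymp\limsup_j\psi_j$ at every point. If the $\psi_j$ are uniformly bounded, so are the $S_nf$.
\end{enumerate}
\end{theorem}

In particular, this determines all the pairs $(D(f),U(f))$, $f\in\AD$.

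The method also gives rates of divergence. Following work of Aubry \cite{Aub06} on $L^p$, Bayart and Heurteaux \cite{BH12} considered the divergence index
$$\beta_f(x)=\limsup_{n\to\infty}\frac{\log^+|S_nf(x)|}{\log\log n}\in[0,1].$$
They proved that, for quasi-all $f\in\CT$, all its level sets have Hausdorff dimension 1. The next theorem solves the inverse problem in the disc algebra.

\begin{theorem}\label{THMINDEX}
A function $\beta$ on $\TT$ is equal to $\beta_f$ for some $f\in\AD$ if and only if $\beta=\limsup_j\frac1j\log_2^+\psi_j$, where $\psi_j\ge0$ is $2^{2^j}$-Lipschitz and $[\psi_j]\le1$.
\end{theorem}

\medskip

We next turn to arbitrary continuous functions. The results above have the following consequences. In both of them $f$ may be taken real-valued, or in $\AD$.

\begin{corollary}\label{CORSETS}
\begin{enumerate}[\rm(1)]
\item The sets $U(f)$, $f\in\CT$, are exactly the null $G_\delta$ sets.
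\item Every $G_{\delta\sigma}$ set contained in a null $F_\sigma$ set is equal to $D(f)$ for some $f\in\CT$.
\end{enumerate}
\end{corollary}

One could now expect every null $G_\delta$ set to be some $D(f)$. This is false.

\begin{theorem}\label{THMDENSE}
Let $f\in\CT$, let $\lambda_n\ge1$ and let $I$ be an open arc. The set of $x\in I$ at which $R_nf(x)/\lambda_n$ does not tend to $0$ is not a dense $G_\delta$ subset of $I$. In particular:
\begin{enumerate}[\rm(1)]
\item if $D(f)$ is a $G_\delta$ set, then it is nowhere dense;
\item if $b>0$ and $\beta_f>b$ on a dense subset of $I$, then $\beta_f$ takes the value $b$ in $I$.
\end{enumerate}
\end{theorem}

Thus the set of Liouville numbers is some $U(f)$, but it is no $D(f)$. By (2), the existence of points of every index, proved generically in \cite{BH12}, holds for \emph{every} continuous function whose index equals 1 on a dense set.

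Recall that a set $E$ is \emph{porous} if, for each $x\in E$, there are $\kappa>0$ and arbitrarily small $r>0$ such that $[x-r,x+r]\setminus E$ contains an arc of length $\kappa r$. Countable unions of porous sets are called \emph{$\sigma$-porous}; they are null and meagre. Outside such a set, continuous functions behave like functions of the disc algebra.

\begin{theorem}\label{THMPOROUS}
For every $f\in\CT$ there is $g\in\AD$ such that $\omega_f\le C\omega_g$ everywhere and $\omega_g\le C\omega_f$ outside a $\sigma$-porous set. In particular, $D(f)$ is obtained by removing a $\sigma$-porous set from a set of sparse type.
\end{theorem}

We do not give an exact criterion for the sets $D(f)$, $f\in\CT$. Our last theorem shows that no criterion of the above kind exists.

\begin{theorem}\label{THMRIGID}
There is a real-valued $F\in\CT$ with the following property. If $h$ is a $\mathcal C^2$ diffeomorphism of $\TT$ and $h^{-1}(D(F))=D(g)$ for some $g\in\CT$, then $h$ is a rotation or a reflection.
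\end{theorem}

Hence the sets of divergence of continuous functions cannot be characterized by topology, density, porosity, the vanishing of Hausdorff measures or capacities, or any other smoothly invariant property. It also follows that $D(F)$ is not the set of divergence of any function of the disc algebra.

\medskip

The rest of this section collects two tools. Section \ref{SECDISC} contains the proofs of Theorems \ref{THMSET}--\ref{THMINDEX} and of Corollary \ref{CORSETS}. Theorems \ref{THMDENSE}--\ref{THMRIGID} are proved in Section \ref{SECCT}.

\subsection{A local form of Carleson's theorem}
Let $e_n(t)=e^{2\pi int}$, and let $\|t\|$ be the distance from $t$ to $\mathbb Z$. If $J$ is an arc, $aJ$ is the concentric arc of length $\min(a|J|,1)$. Put
$$S_{a,b}g=\sum_{a\le k\le b}\hat g(k)e_k,\qquad g^*=\sup_{a\le b}|S_{a,b}g|.$$
The Carleson--Hunt theorem \cite{Car66,Hun68} states that $\|g^*\|_2\le C\|g\|_2$. For $n\in\mathbb Z$ and $0<r\le1/2$, define
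$$T_{n,r}g(x)=\int_{r<|t|\le1/2}g(x-t)e_n(t)\cot(\pi t)\,dt,\qquad T^*g=\sup_{n,r}|T_{n,r}g|.$$
The following facts are standard.

\begin{lemma}\label{LEMLOCAL}
Let $\|g\|_\infty\le1$.
\begin{enumerate}[\rm(1)]
\item If $a\le b$ and $r(b-a)\le4$, then $\big|S_{a,b}g-\frac1{2i}(T_{b,r}g-T_{a,r}g)\big|\le C$.
\item $|T_{n,r}g|\le2\max\{|S_{a,b}g|;\ n-\frac1r\le a\le b\le n+\frac1r\}+C$.
\item If $\|x-y\|\le2r$, then $|T_{n,r}g(y)-e_n(y-x)T_{n,r}g(x)|\le C$.
\item For every arc $J$ with $|J|\le1/3$, there is a function $\Delta_J$, of mean at most $C$ on $J$, such that for all $x,y\in J$ and all $n,r$,
$$|T_{n,r}g(y)-e_n(y-x)T_{n,\max(r,|J|)}g(x)|\le\Delta_J(y).$$
If $g$ vanishes on $3J$, then $\Delta_J\le C$.
\end{enumerate}
In particular, $g^*-C\le T^*g\le2g^*+C$.
\end{lemma}

\begin{proof}
For (1), use the identity
$$\sum_{k=a}^be_k(t)=\frac{e_b(t)-e_a(t)}{2i}\cot(\pi t)+\frac{e_b(t)+e_a(t)}2$$
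when $|t|>r$, and the bound $b-a+1$ when $|t|\le r$.

For (2), let $q=\lfloor1/r\rfloor$. The conjugate Fej\'er kernel $\sum_{|k|<q}-i\,\mathrm{sgn}(k)(1-|k|/q)e_k(t)$ is $O(q)$ and differs from $\cot(\pi t)$ by $O(1/(qt^2))$ \cite[Ch.~III]{Zyg}. Hence $e_{-n}T_{n,r}g$ differs by $O(1)$ from a conjugate Fej\'er mean of $e_{-n}g$. Up to a unimodular factor, this mean is an average of the functions $S_{n+1,n+k}g-S_{n-k,n-1}g$, $0\le k<q$.

Point (3) holds because translating $\cot(\pi t)\one_{\{\|t\|>r\}}$ by at most $2r$ changes it by $O(1)$ in $L^1$.

For (4), take $\Delta_J=C+2T^*(g\one_{3J})$. The inequality follows from (3), because for $r<|J|$ and $y\in J$ the difference $T_{n,r}g(y)-T_{n,|J|}g(y)$ depends only on $g\one_{3J}$. By (2), the mean of $\Delta_J$ is at most $C+4|J|^{-1/2}\|(g\one_{3J})^*\|_2\le C$.
\end{proof}

\subsection{Functions of bounded lower oscillation}
For every arc $J$, the mean of $\psi-\min_J\psi$ over $J$ is at most $[\psi]$. If $[\psi]\le1$, the John--Nirenberg inequality \cite{JN61} therefore gives
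\begin{equation}\label{EQJN}
\big|\{y\in J;\ \psi(y)\ge\min\nolimits_J\psi+t\}\big|\le Ce^{-ct}|J|.
\end{equation}
Convolution with a smooth probability density does not increase $[\psi]$.

Examples come from the theorem of Coifman and Rochberg \cite{CR80}, which states that $M\big((Mg)^{1/2}\big)\le C(Mg)^{1/2}$. If $K$ is a finite union of arcs and $p>0$, put
$$\theta_{K,p}=\max\Big(0,\ 1+\frac1p\log_2M\one_K\Big).$$
This function is continuous and takes its values in $[0,1]$. It equals 1 on $K$ and vanishes where $M\one_K\le2^{-p}$. By the theorem just quoted and Jensen's inequality, $M\theta_{K,p}\le\theta_{K,p}+C/p$. Hence
\begin{equation}\label{EQCR}
[\theta_{K,p}]\le C/p\quad\text{as soon as $\theta_{K,p}$ vanishes somewhere.}
\end{equation}

\begin{lemma}\label{LEMSPARSE}
A set $E$ is of sparse type if and only if $E=\{\limsup_j\psi_j>0\}$ for some admissible sequence $(\psi_j)$. One may require $\psi_j\le1$.
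\end{lemma}

\begin{proof}
Let $(\psi_j)$ be admissible and $E=\{\limsup_j\psi_j>0\}$. This set is null, so $E\ne\TT$. For a rational $t>0$, choose finite unions of arcs with $\{\psi_j\ge3t\}\subset K_j\subset\{\psi_j>2t\}$. Then $E$ is the union over $t$ of the sets $\limsup_jK_j$. If $x\notin E$ and $j$ is large, then $\psi_j(x)\le t$, and Chebyshev's inequality gives $M\one_{K_j}(x)\le[\psi_j]/t$. Cut the indices into consecutive finite groups, so that the sum of the $[\psi_j]/t$ over the $l$-th group is at most $2^{-l}$ for $l\ge2$. The unions of the $K_j$ over the groups form a sequence with the same upper limit, which is sparse at every $x\notin E$.

Conversely, let $E=\bigcup_{m\ge1}\limsup_jK_{m,j}$ be of sparse type, and fix $x_0\notin E$. Let $L_{m,l}$ be the union of the $K_{m,j}$ with $l^2<j\le(l+1)^2$, and put $\psi_{m,l}=2^{-m}\theta_{L_{m,l},l^2}$. If $x\notin E$ and $m$ is fixed, then $\psi_{m,l}(x)=0$ for all large $l$. For each $m$, discard the finitely many $l$ with $\psi_{m,l}(x_0)\ne0$. The remaining functions satisfy $[\psi_{m,l}]\le C2^{-m}l^{-2}$ by \eqref{EQCR}. In any enumeration they form an admissible sequence, which tends to 0 outside $E$. On $\limsup_jK_{m,j}$ its upper limit is at least $2^{-m}$.
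\end{proof}

Theorem \ref{THMSET} follows at once from this lemma and Theorem \ref{THMOSC}.

\section{Divergence of the Fourier series of functions of the disc algebra}\label{SECDISC}

The idea of this section is that, up to constants, the maximal partial sums of bounded polynomials are exactly the functions $\psi$ with $[\psi]\le1$. One half of this is close to Hunt's exponential inequality \cite{Hun68}. For the other half we need polynomials whose partial sums are large on a given set and are, at the same time, controlled from above at \emph{every} point.

\subsection{The necessary conditions}
For a trigonometric polynomial $P$, put
$$\Psi P=\sup\{|T_{n,r}P|;\ |n|r\ge2\}.$$

\begin{lemma}\label{LEMPSI}
If $P$ has degree at most $d$ and $\|P\|_\infty\le1$, then $\Psi P$ is $Cd^2$-Lipschitz, $[\Psi P]\le C$, and
$$\sup_{m\ge0}|S_mP|-C\le\Psi P\le2P^*+C.$$
\end{lemma}

\begin{proof}
The $T_{n,r}$ are Fourier multipliers with uniformly bounded symbols, which gives the Lipschitz bound. The right-hand inequality follows from Lemma \ref{LEMLOCAL}(2). The left-hand one follows from Lemma \ref{LEMLOCAL}(1) with $r=2/m$, the case $m<4$ being trivial. In particular $\int\Psi P\le C$, which bounds the means over arcs longer than $1/3$. If $|J|\le1/3$ and $x,y\in J$, Lemma \ref{LEMLOCAL}(4) gives $\Psi P(y)\le\Psi P(x)+\Delta_J(y)$. Thus $M\Psi P\le\Psi P+C$.
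\end{proof}

Let $f\in\CT$. The de la Vall\'ee Poussin means $V_Nf=\frac1N\sum_{N\le k<2N}S_kf$ are bounded by $3\|f\|_\infty$ and converge uniformly to $f$. Given integers $N_j$ with $N_{j+1}\ge2N_j$, set
$$P_j=V_{N_{j+1}}f-V_{N_j}f,\qquad\psi_j=\Psi P_j.$$
Since $S_mS_k=S_{\min(m,k)}$, we have $S_mP_j=0$ for $m\le N_j$, and
\begin{align}
|S_mP_j|&\le2\max_{N_j\le k\le2N_{j+1}}|R_kf|&&\text{for all }m,\label{EQVP1}\\
S_mf&=V_{N_j}f+S_mP_j+S_mP_{j+1}&&\text{for }N_{j+1}\le m\le N_{j+2}.\label{EQVP2}
\end{align}

\begin{proof}[Proof of Theorem \ref{THMOSC}(1)]
Choose the $N_j$ so that $\|P_j\|_\infty\le2^{-j}$. By Lemma \ref{LEMPSI}, $(\psi_j)$ is admissible, and \eqref{EQVP2} gives
\begin{equation}\label{EQUPPER}
\omega_f\le2\limsup_j\psi_j.
\end{equation}
So far we have only used the continuity of $f$. If $f\in\AD$, then $P_j^*\le2\sup_m|S_mP_j|$. Lemma \ref{LEMPSI} and \eqref{EQVP1} then give $\limsup_j\psi_j\le8\omega_f$.
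\end{proof}

\subsection{The building blocks}
We shall use twice the following form of the Hahn--Banach theorem. Let $\mathcal K$ be a convex set of real continuous functions on a compact set. Suppose that, for every probability measure $\nu$, some $\varphi\in\mathcal K$ satisfies $\int\varphi\,d\nu<t$. Then some $\varphi\in\mathcal K$ satisfies $\varphi<t$ everywhere.

The first lemma is essentially known. The dual use of Carleson's theorem goes back to Vinogradov \cite{Vin76}, and much more precise correction theorems are due to Kislyakov \cite{Kis95}. We prove the version that we need.

\begin{lemma}\label{LEMV}
For every open set $A\subset\TT$ there is a smooth function $v$, with compact support in $A$, such that $0\le v\le1$, $\int v\ge|A|/2$ and $\|v^*\|_\infty\le C$.
\end{lemma}

\begin{proof}
Assume $A\ne\emptyset$, and let $\mathcal V$ be the convex set of the functions having all these properties except perhaps the last one. For $v\in\mathcal V$ the function $v^*$ is continuous, and the continuous majorants of these functions $v^*$ form a convex set. So it is enough to find, for a given probability measure $\nu$, some $v\in\mathcal V$ with $\int v^*d\nu\le C$.

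Choose a compact set $A'\subset A$ with $|A'|\ge\frac34|A|$, and an even smooth probability density $\kappa$ such that $A'+\operatorname{supp}\kappa\subset A$. Put $w=\nu*\kappa$ and $\lambda=12/|A|$. Let $Q$ run over the maximal dyadic arcs on which the mean of $w$ exceeds $\lambda$. Their total length is at most $1/\lambda$, so $B=A'\setminus\bigcup3Q$ has measure at least $|A|/2$. Hence $v=\one_B*\kappa$ belongs to $\mathcal V$, and
$$\int v^*d\nu\le\int(\one_B)^*\,w\le C+\int(T^*\one_B)\,w.$$
Let $w_0$ be obtained by replacing $w$, on each $Q$, by its mean. Then $\int w_0=1$ and $w_0\le2\lambda$. Since $\one_B$ vanishes on $3Q$, Lemma \ref{LEMLOCAL}(4) shows that the oscillation of $T^*\one_B$ on $Q$ is at most $C$. Therefore
$$\int v^*d\nu\le C+2\int(\one_B)^*\,w_0\le C+C|B|^{1/2}\lambda^{1/2}\le C.\qedhere$$
\end{proof}

Let $\tilde u$ denote the conjugate function of $u$, so that $|\tilde u|\le2u^*$ when $u$ is smooth. Kahane and Katznelson \cite{KK66} use a bounded function whose conjugate is large on a given small set; see also \cite[Section 3.2]{BH12}. We need in addition that no partial sum is much larger, anywhere.

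\begin{lemma}\label{LEMBASIC}
There is an absolute constant $p_0$ with the following property. Let $p\ge p_0$ be an integer, let $I$ be an arc with $|I|\le1/8$, and let $K$ be a compact set with $|K\cap3I|\le2^{-p}|I|$. Then there is a real smooth function $u$, supported in $3I\setminus K$, such that
$$\|u\|_\infty\le1,\qquad\|u^*\|_\infty\le Cp,\qquad\tilde u\ge cp\ \text{ on }K\cap2I.$$
\end{lemma}

\begin{proof}
Put $\ell=|I|$ and let $O$ be the interior of $3I\setminus K$. The support condition and the first two inequalities define a convex set of functions. So it is enough to fix a probability measure $\mu$ on $K\cap2I$ and to find $u$ in this set with $\int\tilde u\,d\mu>cp$.

The function
$$H(z)=\int\frac{e_1(t)+z}{e_1(t)-z}\,d\mu(t)$$
has positive real part in the unit disc, and $H(0)=1$. Outside the support of $\mu$ its boundary value is $i\tilde\mu(y)$, where $\tilde\mu(y)=\int\cot\pi(y-t)\,d\mu(t)$. For $\lambda>0$, the harmonic function $\re\frac H{\lambda+H}$ lies between 0 and 1. The mean value property gives
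$$\frac1{\lambda+1}\le|K\cap3I|+\int_O\frac{\tilde\mu^2}{\lambda^2+\tilde\mu^2}+\frac1{\lambda^2}\int_{\TT\setminus3I}\tilde\mu^2.$$
The last integral is at most $C/\ell$. Integrating over $1/\ell\le\lambda\le2^p/\ell$, we obtain
\begin{equation}\label{EQLOG}
\frac\pi2\int_O\min\big(|\tilde\mu|,2^p/\ell\big)\ge p\log2-C.
\end{equation}
Consider the disjoint open sets
$$A_k^\pm=\{y\in O;\ 2^k<\pm\ell\tilde\mu(y)<2^{k+1}\}\quad(0\le k<p)$$
and $A_p^\pm=\{y\in O;\ \pm\ell\tilde\mu(y)>2^p\}$. The level sets of $\tilde\mu$ in $O$ are countable, since $\tilde\mu'<0$ there. Hence \eqref{EQLOG} implies $\sum_{k,\pm}2^k|A_k^\pm|/\ell\ge cp-C$.

Let $v_k^\pm$ be given by Lemma \ref{LEMV} for $A_k^\pm$, and put $u=\sum_{k=0}^p(v_k^--v_k^+)$. Then $|u|\le1$, $u^*\le Cp$, and
$$\int\tilde u\,d\mu=-\int u\tilde\mu\ge\frac1{2\ell}\sum_{k,\pm}2^k|A_k^\pm|\ge cp-C.$$
This is enough if $p_0$ is large.
\end{proof}

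We can now prove a converse to Lemma \ref{LEMPSI}.

\begin{proposition}\label{PROPSYNTH}
Let $N$ be an integer larger than a suitable absolute constant, and let $\psi\ge0$ be $N$-Lipschitz with $[\psi]\le1$. There is a nonempty family of at most $N$ trigonometric polynomials $u_l$, of degree less than $N^2$, such that at every point
$$\sum_l|u_l|\le C,\qquad c\psi-C\le\max_lu_l^*\le C\psi+C.$$
\end{proposition}

\begin{proof}
Let $k_0\ge4$ be a large absolute constant. For $k\ge k_0$, put
$$G_k=\{\psi>2^k\},\qquad K_k=\{\psi\ge2^{k+1}\}.$$
If $K_{k_0}$ is empty, take $u_1=0$. Since $\int\psi\le1$, we have $G_k\ne\TT$. The maximal dyadic arcs $I$ satisfying $\dist(I,\TT\setminus G_k)\ge2|I|$ cover $G_k$ and have length at most $1/8$. Every point of such an arc is within $6|I|$ of $\TT\setminus G_k$. It follows that the arcs $3I$ lie in $G_k$ and have bounded overlap.

Keep only the arcs $I$ that meet $K_k$. They satisfy $|I|\ge2^k/(6N)\ge2/N$, so there are at most $N$ pairs $(k,I)$ altogether. The arc $13I$ contains a point where $\psi\le2^k$. By \eqref{EQJN}, we have $|K_k\cap3I|\le2^{-p}|I|$ for an integer $p\asymp2^k$, $p\ge p_0$. Let $u_{k,I}$ be the function given by Lemma \ref{LEMBASIC}.

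This function is supported in $G_k\setminus K_k$, and these sets are disjoint for different $k$. Hence $\sum_{k,I}|u_{k,I}|\le C$. On $G_k$ we have $u_{k,I}^*\le C2^k\le C\psi$. A point outside $G_k$ is at distance at least $|I|$ from $3I$, and $|\sum_{a\le n\le b}e_n(t)|\le1/(2\|t\|)$. So $u_{k,I}^*\le C$ outside $G_k$. Thus $u_{k,I}^*\le C\psi+C$ everywhere.

The polynomials $u_l$ are the Fej\'er means $\sigma u_{k,I}$ of order $N^2$. The Fej\'er kernel is a probability density and $\sigma\psi\le\psi+C$, so both upper bounds persist. For the lower bound we may assume that $2^{k+2}\le\psi(x)<2^{k+3}$ with $k\ge k_0$. Then $x$ lies in one of the arcs $I$ attached to $k$, and $[x-1/N,x+1/N]\subset K_k\cap2I$. On this interval $\tilde u_{k,I}\ge c2^k$, while $|\tilde u_{k,I}|\le C2^k$ everywhere. The mass of the Fej\'er kernel outside $[-1/N,1/N]$ is at most $C/N$. Hence
$$2(\sigma u_{k,I})^*(x)\ge\sigma\tilde u_{k,I}(x)\ge c2^k\ge c\psi(x).\qedhere$$
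\end{proof}

\subsection{Putting the blocks together}

\begin{proof}[Proof of Theorem \ref{THMOSC}(2)]
Let $\veps_j=[\psi_j]+2^{-j}$. Apply Proposition \ref{PROPSYNTH} to a mollification of $\psi_j/\veps_j$ that is uniformly within 1 of it, and multiply the result by $\veps_j$. We get finitely many polynomials $u_{j,l}$ with
$$\sum_l|u_{j,l}|\le C\veps_j,\qquad c\psi_j-C\veps_j\le\max_lu_{j,l}^*\le C\psi_j+C\veps_j.$$
List them, by increasing $j$, as $w_1,w_2,\dots$ Then $\sum_s|w_s|$ converges uniformly, and $\limsup_sw_s^*\asymp\limsup_j\psi_j$. Choose integers $m_s>2\deg w_s$ with $m_{s+1}\ge8m_s>0$, and set
$$f=\sum_s\big(e_{m_s}w_s+e_{2m_s}w_s+ie_{3m_s}w_s\big)\in\AD.$$
The spectra of the terms lie in successive disjoint intervals of positive integers. So $S_nf$ is a sum of complete terms and of at most one incomplete term. This gives the statement on uniform boundedness, and also
$$\omega_{\re f}\le\omega_f\le\limsup_sw_s^*.$$

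For the opposite inequality, observe that
$$\max\big(|\re z\zeta|,\,|\re z\zeta^2|,\,|\re iz\zeta^3|\big)\ge c|z|\qquad(z\in\mathbb C,\ |\zeta|=1).$$
Indeed, if $|z|=1$ and the first two quantities vanish, then $\zeta=\pm1$, $z=\pm i$, and the third one equals 1; the claim follows by compactness. Take $z=S_{a,b}w_s(x)$ and $\zeta=e_{m_s}(x)$. Each of the three real parts is then a difference of two partial sums of $\re f$ at $x$, whose indices tend to infinity with $s$. Hence $2\omega_{\re f}\ge c\limsup_sw_s^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THMINDEX}]
Put $N_j=2^{2^j}$. Then $\log\log n=j\log2+O(1)$ for $N_j\le n\le N_{j+3}$.

Let $f\in\AD$ and $\psi_j=\Psi P_j$. By Lemma \ref{LEMPSI}, \eqref{EQVP1} and \eqref{EQVP2}, we have $\beta_f=\limsup_j\frac1j\log_2^+\psi_j$. Moreover $[\psi_j]\le C\|f\|_\infty$, and $\psi_j$ is $C\|f\|_\infty N_{j+2}$-Lipschitz. It remains to divide by a constant and to shift the index by 2.

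Conversely, for all large $j$, let $u_{j,l}$, $1\le l\le N_j$, be given by Proposition \ref{PROPSYNTH} for $\psi_j$ and $N_j$, the list being completed with zeros. Set
$$f=\sum_j\frac1{j^2}\sum_le_{(l+1)N_j^3}\,u_{j,l}\in\AD.$$
The terms of rank $j$ have their spectra in disjoint subintervals of $(N_j^3,N_{j+1}^3)$. Up to a bounded additive error, the maximum of $|S_nf|$ over $N_j^3\le n\le N_{j+1}^3$ is therefore comparable to $j^{-2}\psi_j$. Hence $\beta_f=\beta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CORSETS}]
(1) We know that $U(f)$ is a null $G_\delta$ set. Conversely, let $U=\bigcap_{m\ge1}G_m$ be null, where the open sets $G_m\ne\TT$ decrease. For each $m$, cover $U$ by countably many arcs $J\subset G_m$ such that
$$\sum_J\frac{|J|}{\dist(J,\TT\setminus G_m)}\le2^{-(m+1)^4}.$$
Split these arcs into finite groups, so that the $j$-th group contributes at most $2^{-(m+j)^4}$ to this sum. Let $K_{m,j}$ be the union of the $j$-th group. Then $M\one_{K_{m,j}}\le2^{-(m+j)^4}$ outside $G_m$. The function $m\,\theta_{K_{m,j},(m+j)^4}$ is at most $m$, equals $m$ on $K_{m,j}$, and vanishes outside $G_m$. By \eqref{EQCR}, these functions form an admissible sequence. Its upper limit is infinite exactly on $U$, and Theorem \ref{THMOSC} applies.

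(2) By Theorem \ref{THMSET}, it is enough to prove that a $G_\delta$ subset $E=\bigcap_mG_m$ of a compact null set $Z$ is of sparse type. Since $Z$ is totally disconnected, each $G_m\cap Z$ is a countable disjoint union of sets that are both open and closed in $Z$. List all these sets, for all $m$, as $L_1,L_2,\dots$ Then $E=\limsup_jL_j$.

Choose $0<r_j\le1/j$ smaller than the distance from $L_j$ to $Z\setminus L_j$. Cover $L_j$ by a finite union of arcs $K_j$, lying within $r_j/2$ of $L_j$, with $|K_j|\le2^{-j-1}r_j$. If $x\notin E$, then $\dist(x,L_j)\ge r_j$ for all large $j$, whether $x\in Z$ or not. So $(K_j)$ is sparse at $x$, and $E=\limsup_jK_j$.
\end{proof}

\section{Divergence of the Fourier series of arbitrary continuous functions}\label{SECCT}

On a short arc, $R_nf$ is close to a function $\alpha e_n+\alpha'e_{-n}$. If both terms are present, this function may have zeros even though its amplitude is large. These zeros form an arithmetic progression. This accounts both for the $\sigma$-porous set of Theorem \ref{THMPOROUS} and for the rigidity in Theorem \ref{THMRIGID}.

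\subsection{Comparison with the disc algebra}

\begin{proof}[Proof of Theorem \ref{THMPOROUS}]
Let $P_j$ and $\psi_j$ be as in the proof of Theorem \ref{THMOSC}(1), and let $g$ be associated with $(\psi_j)$ by Theorem \ref{THMOSC}(2). By \eqref{EQUPPER}, $\omega_f\le C\omega_g$. We shall show that, for every rational $t>0$ and every $N$, the set
$$X=\big\{x;\ \limsup\nolimits_j\psi_j(x)>t\ \text{ and }\ |R_kf(x)|<t/10\text{ for all }k\ge N\big\}$$
is porous. This is enough, since $\limsup_j\psi_j\le10\,\omega_f$ outside these sets.

Let $x\in X$, and let $j$ be large with $\psi_j(x)>t$. There are $n,r$ with $|n|r\ge2$ and $|T_{n,r}P_j(x)|>t$. Below, $o(1)$ refers to $j\to\infty$. By Lemma \ref{LEMLOCAL}(2), $|S_{a,b}P_j(x)|\ge t/2-o(1)$ for some $a,b$ within $|n|/2$ of $n$. By Lemma \ref{LEMLOCAL}(1), there is $m\in\{a,b\}$ with $|T_{m,1/|n|}P_j(x)|\ge t/2-o(1)$. Points (1) and (3) of the same lemma now give, for $\|y-x\|\le1/|m|$,
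$$S_{|m|}P_j(y)=\alpha e_m(y)+\alpha'e_{-m}(y)+o(1),\qquad|\alpha|\ge t/4-o(1).$$
This range of $y$ contains an arc of length $1/(4|m|)$ on which $\re(\alpha\overline{\alpha'}e_{2m})\ge0$. On that arc $|S_{|m|}P_j|\ge t/5$, so by \eqref{EQVP1} it does not meet $X$. Finally $|m|>N_j$, because $S_{|m|}P_j\ne0$. Hence $1/|m|$ is as small as we wish.
\end{proof}

\subsection{Two lemmas}\label{SECTWO}
Fix $f\in\CT$ and $\lambda_n\ge1$. Put $\rho_n=R_nf/\lambda_n$, and let $D$ be the set where $\rho_n$ does not tend to 0. It is null by Carleson's theorem.

Call \emph{sinusoid} a function $\tau=\alpha e_n+\alpha'e_{-n}$, $n\ge0$. There is an absolute constant $C_0\ge1$ such that, for every sinusoid and every arc $J$,
\begin{equation}\label{EQSIN}
\sup_J|\tau|^2\le\frac{C_0}{|J|}\int_J|\tau|^2.
\end{equation}
If $n|J|\ge1$, both sides are comparable to $|\alpha|^2+|\alpha'|^2$. Otherwise \eqref{EQSIN} follows by rescaling $J$ to $[0,1]$ and by compactness of the set of normalized solutions of $\tau''+a^2\tau=0$, $0\le a\le2\pi$.

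\begin{lemma}\label{LEMSIN}
Let $\eta>0$. For every sufficiently short arc $J$ there are a set $X_J\subset J$ with $|X_J|\le\eta|J|$, and sinusoids $\tau_n$, such that $|\rho_n-\tau_n|\le\eta$ on $J\setminus X_J$ for every $n$.
\end{lemma}

\begin{proof}
We may assume $\lambda_n=1$. Let $g=f-V_Nf$, so that $\rho_n=S_ng-g$ for $n\ge2N$. By points (1) and (4) of Lemma \ref{LEMLOCAL}, there are sinusoids $\tau_n$ such that the mean over $J$ of $\sup_{n\ge2N}|\rho_n-\tau_n|$ is at most $C\|g\|_\infty$. Choose $N$ so that this bound is at most $\eta^2$, and apply Chebyshev's inequality. The finitely many remaining $\rho_n$ are within $\eta$ of a constant on every short arc.
\end{proof}

\begin{lemma}\label{LEMBAIRE}
Let $I_0$ be an open arc and let $G_m$, $m\ge1$, be open sets with $\bigcap_mG_m\subset D$.
\begin{enumerate}[\rm(1)]
\item There are integers $m,N$, a number $\delta>0$ and an open arc $I\subset I_0$ such that the set
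$$Y=Y(I,N,\delta)=\{x\in I;\ |\rho_n(x)|<\delta\text{ for all }n\ge N\}$$
satisfies $|Y|>0$ and $|Y\cap G_m|=0$.
\item Let $\veps>0$, and let $Z$ be a closed set, disjoint from $D$, with $|Z\cap Y|>0$. There are $N'\ge N$ and an open arc $I'\subset I$ such that $|Z\cap Y\cap I'|>0$ and
\begin{itemize}
\item $|\rho_n|\le\veps\delta$ almost everywhere on $Z\cap Y\cap I'$, for $n\ge N'$;
\item $|\rho_n|<\delta$ on $I'$, for $N\le n<N'$.
\end{itemize}
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (1) fails. Put $I_1=I_0$ and choose $N_1$ with $|Y(I_1,N_1,1)|>0$. Assume that $Y(I_m,N_m,1/m)$ has positive measure. Then so has its intersection with $G_m$. Since $\rho_n\to0$ almost everywhere, there is $N_{m+1}>N_m$ such that
$$G_m\cap Y(I_m,N_m,1/m)\cap Y\big(I_m,N_{m+1},1/(m+1)\big)$$
has positive measure. Take a density point belonging to this set. Around it choose an open arc $I_{m+1}$, with closure in $I_m\cap G_m$, on which $|\rho_n|<1/m$ for $N_m\le n<N_{m+1}$. The induction can continue. A point common to all the $I_m$ lies in $\bigcap_mG_m$ but not in $D$, a contradiction.

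For (2), let $W\subset Z$ be the support of the restriction of the Lebesgue measure to $Z\cap Y$. We have $\rho_n\to0$ at every point of the nonempty locally compact set $W\cap I$. By Baire's theorem, there are $N'\ge N$ and an open arc $I''\subset I$ meeting $W$ such that $|\rho_n|\le\veps\delta$ on $W\cap I''$ for $n\ge N'$. The set $Y\cap W\cap I''$ has positive measure. Take for $I'$ a small enough neighbourhood of one of its points.
\end{proof}

We shall always apply (2) with $\veps=1/(8\sqrt{C_0})$. Let then $J\subset I'$ be an arc to which Lemma \ref{LEMSIN} applies, with $\eta\le\min(\veps\delta,1/(8C_0))$. The two lemmas give
\begin{equation}\label{EQSMALL}
|\tau_n|\le2\veps\delta\quad\text{a.e. on }(J\cap Z\cap Y)\setminus X_J,\quad\text{for }n\ge N'.
\end{equation}
If $\sup_J|\tau_n|\le\delta/2$ for all $n\ge N'$, then $J\setminus X_J\subset Y$. Thus
\begin{equation}\label{EQBACK}
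\sup_{n\ge N'}\sup_J|\tau_n|\le\delta/2\ \Longrightarrow\ |J\setminus Y|\le\eta|J|.
\end{equation}
Here is a first consequence:
\begin{equation}\label{EQGAP}
|J\setminus(Z\cap Y)|\le\frac{|J|}{4C_0}\ \Longrightarrow\ |J\setminus Y|\le\eta|J|.
\end{equation}
Indeed, for $n\ge N'$, \eqref{EQSIN} and \eqref{EQSMALL} give $\sup_J|\tau_n|^2\le4C_0\veps^2\delta^2+\frac12\sup_J|\tau_n|^2$, and \eqref{EQBACK} applies.

\subsection{Dense $G_\delta$ sets}

\begin{proof}[Proof of Theorem \ref{THMDENSE}]
Suppose that the trace of $D$ on the given arc is $\bigcap_mG_m$, where the $G_m$ are dense open subsets of that arc. Apply Lemma \ref{LEMBAIRE} to an open arc $I_0$ whose closure lies in the given arc. In part (2) take $Z=\overline{I_0}\setminus G_m$, which is disjoint from $D$ and contains almost all of $Y$.

Let $x_0\in I'$ be a density point of $Y$, and let $x_1\in I'\cap G_m$. Slide an arc $J$ of small fixed length inside $I'$, its centre moving from $x_0$ to $x_1$. The ratio $|J\setminus Y|/|J|$ varies continuously from a value close to 0 to the value 1. By \eqref{EQGAP} it avoids the interval $\big(\frac1{8C_0},\frac1{4C_0}\big]$, a contradiction.

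Statement (1) is the case $\lambda_n=1$. For (2), take $\lambda_n=\log^b(n+3)$. If $\beta_f$ omitted the value $b$ on the arc, then on this arc the set $D$ would coincide both with the dense set $\{\beta_f>b\}$ and with the $G_\delta$ set $\{\sup_n|\rho_n|=\infty\}$.
\end{proof}

\subsection{A rigid set of divergence}
We now prove Theorem \ref{THMRIGID}. The function $F$ is a variant of Fej\'er's classical example. Let $q_j=2^{4^j}$ and $n_j=q_j^3$, so that $q_{j+1}=q_j^4$ and $2^{j^2}\le q_j^{1/4}$. Put
$$F(x)=\sum_{j\ge1}\frac2{j^2}\cos(2\pi n_jx)\sum_{k=1}^{2^{j^2}}\frac{\sin(2\pi kq_jx)}k.$$
Recall that, u[]niformly in $K\ge1$ and $t$,
$$\sum_{k\le K}\frac{\sin2\pi kt}k=O(1),\qquad\sum_{k\le K}\frac{\cos2\pi kt}k=\log\min\Big(K,\frac1{\|t\|}\Big)+O(1).$$
Hence $F$ is continuous. The positive frequencies of its $j$-th term are the $n_j\pm kq_j$, which lie in $[n_j/2,3n_j/2]$. For $n_j/2\le n<n_{j+1}/2$, the addition formulas give
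$$R_nF(x)=-\frac{\sin(2\pi n_jx)}{j^2}\sum_{k_0<k\le2^{j^2}}\frac{\cos(2\pi kq_jx)}k+O(1/j),$$
where $k_0=k_0(n)$ takes every value from 0 to $2^{j^2}$. Consequently,
$$D(F)=\Big\{x;\ \limsup_ja_j(q_jx)\,|\sin2\pi n_jx|>0\Big\},\qquad a_j(t)=\min\Big(1,\frac1{j^2}\log_2\frac1{\|t\|}\Big).$$

Let $h$ be a $\mathcal C^2$ diffeomorphism that is neither a rotation nor a reflection, and lift it to $\mathbb R$. There is an open arc $I_0$ on which $|h''|$ is bounded below. Suppose that $h^{-1}(D(F))=D(f)$ with $f\in\CT$. We use the notation of Section \ref{SECTWO} with $\lambda_n=1$, and we write $C_h,c_h$ for constants depending on $h$. Thus
$$D=\{\limsup\nolimits_j\varphi_j>0\},\qquad\varphi_j=a_j(q_jh)\,|\sin2\pi n_jh|.$$
Apply Lemma \ref{LEMBAIRE}(1) to $G_m=\bigcup_{j\ge m}\{\varphi_j>1/2\}$. This gives $m$, $\delta$ and a set $Y$ with $|Y\cap G_m|=0$. The idea is that the points near the zeros of $\sin2\pi n_jh$ cannot also be near the zeros of a sinusoid. They will therefore force $Y$ to spread until it meets $G_m$ in positive measure.

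\medskip
\noindent\emph{Step 1: a closed set of points of convergence.}
Choose $\eta_j\ge1/j$ tending to 0 so slowly that, for large $j$, Lemma \ref{LEMSIN} applies with $\eta=\eta_j$ to all arcs of length at most $1/j$. Choose $\gamma_j\in[\sqrt{\eta_j},2\sqrt{\eta_j}]$ such that $\{\varphi_j=\gamma_j\}$ is null. Put
$$Z=\{x;\ \varphi_j(x)\le\gamma_j\text{ for all }j\ge j_0\},\qquad B_j=\{\|q_jh\|<2^{-j/2}\}.$$
The set $Z$ is closed and disjoint from $D$. Outside $B_j$ we have $\varphi_j\le1/j\le\gamma_j$, for $j$ large. Moreover, the density of $B_j$ in any arc of length at least $1/q_j$ is at most $C_h2^{-j/2}$. So we may fix $j_0$ large enough that $|Z\cap Y|>0$. Let $I'$ and $N'$ be given by Lemma \ref{LEMBAIRE}(2).

Fix a density point $x_0$ of $Z\cap Y$ in $Z\cap Y\cap I'$, which lies in only finitely many $B_k$ and satisfies $\varphi_k(x_0)<\gamma_k$ for all $k\ge j_0$. From now on $j$ is a large integer. Let $p$ be an integer nearest to $q_jh(x_0)$, and consider the nested arcs
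$$J_s=\{y;\ |q_jh(y)-p|\le2^{-s}\},\qquad1\le s\le j^2.$$
They lie in $I'$, and $x_0\in J_1$. Also $|J_s|\le C_h|J_{s+1}|$ and $|J_s|\ge c_hq_j^{-5/4}$. We claim that
\begin{equation}\label{EQZ}
\big|(J_s\cap\{\varphi_j\le\gamma_j\})\setminus Z\big|\le\eta_j|J_s|.
\end{equation}
To see this, let $y\in J_1$ and $j_0\le k<j$. If $x_0\notin B_k$, then $\|q_kh(y)\|\ge2^{-k/2}-q_k/q_j\ge2^{-k}$, so that $\varphi_k(y)\le1/k\le\gamma_k$. For the finitely many other $k$, the same conclusion holds by continuity. Finally, the sets $B_k$ with $k>j$ together have density at most $C_h2^{-j/2}\le\eta_j$ in $J_s$.

\medskip
\noindent\emph{Step 2: equidistribution.}
Let $\Theta(t)=\max(0,1-2\pi\|t\|/\gamma_j)$. Its mean is $\bar w=\gamma_j/(2\pi)$, and its Fourier coefficients are nonnegative with sum 1. Put $w=\Theta(n_jh)$. Then $\varphi_j\le\gamma_j$ wherever $w>0$. Van der Corput's second derivative estimate \cite[Ch.~V]{Zyg}, applied to the phases $kn_jh(y)+ny$ with $k\ne0$, gives
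$$\Big|\int_J(w-\bar w)e_n\Big|\le C_hn_j^{-1/2}$$
for every arc $J\subset I_0$ and every $n\in\mathbb Z$. It follows that, for every sinusoid $\tau$,
\begin{equation}\label{EQVDC}
\Big|\int_{J_s}(w-\bar w)|\tau|^2\Big|\le C_hn_j^{-1/2}\sup_{J_s}|\tau|^2\le\eta_j|J_s|\sup_{J_s}|\tau|^2.
\end{equation}
Indeed, let $n$ be the frequency of $\tau$. If $n|J_s|\ge1$, expand $|\tau|^2$ into three exponentials, whose coefficients are bounded by $\sup_{J_s}|\tau|^2$. If $n|J_s|<1$, the variation of $|\tau|^2$ on $J_s$ is at most $5\sup_{J_s}|\tau|^2$, and we integrate by parts. The last inequality in \eqref{EQVDC} holds because $n_j^{-1/2}=q_j^{-3/2}$.

\medskip
\noindent\emph{Step 3: the set $Y$ spreads.}
We prove by induction on $s$ that
\begin{equation}\label{EQIND}
|J_s\setminus Y|\le\eta_j|J_s|.
\end{equation}
For $s=1$ this follows from \eqref{EQGAP}, since $x_0$ is a density point of $Z\cap Y$. Assume \eqref{EQIND} for some $s<j^2$, and write $J=J_{s+1}$. Then $|J\setminus Y|\le C_h\eta_j|J|$. Together with \eqref{EQZ}, this shows that $J\cap\{w>0\}$ is contained in $(Z\cap Y)\setminus X_J$, up to a set of measure $C_h\eta_j|J|$.

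Fix $n\ge N'$ and put $\Sigma=\sup_J|\tau_n|^2$, where $\tau_n$ is attached to $J$. The case $\tau=1$ of \eqref{EQVDC} gives $\int_Jw\le2\bar w|J|$. By \eqref{EQSIN}, \eqref{EQVDC} and \eqref{EQSMALL},
$$\frac{\bar w|J|}{C_0}\,\Sigma\le\int_Jw|\tau_n|^2+\eta_j|J|\Sigma\le8\veps^2\delta^2\,\bar w|J|+C_h\eta_j|J|\Sigma.$$
Now $\eta_j/\bar w\to0$, so for large $j$ the last term is at most half of the left-hand side. Hence $\Sigma\le16C_0\veps^2\delta^2=\delta^2/4$, and \eqref{EQBACK} gives \eqref{EQIND} for $s+1$. None of the largeness conditions imposed on $j$ depends on $s$.

\medskip
We conclude by taking $s=j^2$ and $j\ge m$. On $J_s$ we have $a_j(q_jh)=1$, and $n_jh$ runs over an interval of length greater than 1. So $\{\varphi_j>1/2\}$ has density at least $c_h$ in $J_s$. For large $j$, \eqref{EQIND} then gives $|Y\cap G_m|>0$. This contradiction proves Theorem \ref{THMRIGID}.\qed

\end{document}
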